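\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\gsw}{\gamma_{\mathrm{sw}}}
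\newcommand{\gne}{\gamma_{\mathrm{ne}}}

\title{Limit shapes in the neutral regions of the five-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the corner weight $r$ of the five-vertex model is less than one, the variational principle leaves the height function undetermined in the so-called neutral regions. De Gier, Kenyon, and Watson conjectured that no limit shape exists there. We disprove this conjecture. For every hexagon, every $r<1$, and each of the four boundary conditions in which the paths have a common entry direction and a common exit direction, the height function converges to a deterministic shape on the whole hexagon. The shape depends on these directions, and for symmetric hexagons we compute it in the neutral regions. For arbitrary directions, every limit law is supported on the same four shapes, and the limit is random for certain critically tuned directions.

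The proofs rest on a formula for the law of the height along an arbitrary down-right cut. It is a product of two determinants, built from a random walk killed when it first hits the height profile from below or from above.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The five-vertex model is a probability measure on families of disjoint monotone lattice paths, in which each corner has weight $r>0$. At $r=1$ it is the uniform measure on lozenge tilings, whose limit shapes are governed by the variational principle of \cite{CKP01}. For $r\ne1$ it is an interacting dimer model. Its Bethe wave functions are those of the totally asymmetric simple exclusion process (TASEP) on a ring; see, e.g., \cite{MS13}.

De Gier, Kenyon, and Watson \cite{dGKW21} computed the surface tension for every $r$. Their variational principle states that, under Dirichlet boundary conditions, the rescaled height function is close to some minimizer of the surface tension integral. For $r>1$ the minimizer is unique. For $r<1$ the surface tension is linear on the slopes $(s,t)$ lying beyond the hyperbola
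\begin{equation}\label{eq:hyperbola}
 st=r^2(1-s)(1-t),
\end{equation}
and uniqueness fails. The minimizers agree in the \emph{repulsive region}, where the slope is in the range of strict convexity, but they can differ in the \emph{neutral regions}. It was conjectured in \cite[Section~1]{dGKW21} that there is ``no limit shape in these regions, and the height function remains random in the scaling limit.'' The example given there is the boxed plane partition, that is, the model on a hexagon.

Exact results for the five-vertex model on hexagons and rectangles can be found in \cite{KP22,BP24,dGKWZ26,CMMOP26}. The slopes on the hyperbola are those of a stochastic vertex model. For the stochastic six-vertex model with \emph{free} exit, limit shapes were studied in \cite{BCG16,RS18,Agg20a}, and the absence of pure states beyond the corresponding curve was proved in \cite{Agg22}. The general concentration and uniqueness results for Dirichlet data \cite{CEP96,LT24} use monotonicity in the boundary condition, which fails for $r<1$. To our knowledge, the conjecture has remained open.

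In this paper, we settle the question for all hexagons and all $r<1$. The conjecture is false: the standard boundary conditions have limit shapes. Macroscopic randomness can be produced by tuning the directions in which the paths cross the boundary, but even then the limit takes at most four values.

\subsection{Limit shapes on the hexagon}

Throughout the paper, $0<r<1$ and $q:=r^2$.

\begin{defn}
Let $a,b,c$ be positive integers. A \emph{configuration} consists of $c$ vertex-disjoint paths in $\bbZ^2$ with steps $(1,0)$ and $(0,-1)$, where path $x$ goes from $(x-1,b+x-1)$ to $(a+x-1,x-1)$. Given $\bfm=(m_1,m_2)\in\{0,\dots,c\}^2$, prolong each path by an entry step and an exit step. The entry step of path $x$ is horizontal if $x\le m_1$ and vertical otherwise. Its exit step is vertical if $x\le m_2$ and horizontal otherwise. Let $\bbP_\bfm$ be the probability measure proportional to $r^{\#\{\text{corners of the prolonged paths}\}}$.
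\end{defn}

These are all the choices of directions for which the prolonged paths remain disjoint. As in \cite[Section~2]{dGKW21}, the directions are part of the Dirichlet data. In four cases all the paths enter in one direction and all exit in one direction. We denote these measures by
\[
 \bbP^{\alpha\beta}:=\bbP_{((1-\alpha)c,\,(1-\beta)c)},\qquad \alpha,\beta\in\{0,1\}.
\]
Under $\bbP^{01}$ and $\bbP^{10}$ the entry and exit steps are parallel. This is the scalar-product boundary condition of \cite{BP24,CMMOP26}.

Set $A:=a+c$, $B:=b+c$, and $T:=A+B$. Label each face of $\bbZ^2$ by its upper right vertex $u=(I,J)$. On the hexagon
\[
 0\le I\le A,\qquad 0\le J\le B,\qquad -b\le I-J\le a,
\]
the height $H(u)$ is the number of paths passing southwest of the face $u$. In asymptotic statements we fix $\sa,\sfb,\sfc>0$, take $(a,b,c)=(\lfloor\sa n\rfloor,\lfloor\sfb n\rfloor,\lfloor\sfc n\rfloor)$, and let $n\to\infty$. We write $\sA,\sB,\sT$ for the limits of $A/n,B/n,T/n$. On the limiting hexagon we set $H_n(u):=H(nu)/n$, with $nu$ rounded to a nearest face.

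\begin{thm}[Existence of limit shapes]\label{thm:main}
For each $\alpha,\beta\in\{0,1\}$ there is a deterministic Lipschitz function $\cH^{\alpha\beta}$ such that, under $\bbP^{\alpha\beta}$,
\[
 \|H_n-\cH^{\alpha\beta}\|_\infty\to0\qquad\text{in probability.}
\]
Moreover, for all $a,b,c$, every face $u$, and every $\lambda>0$,
\begin{equation}\label{eq:conc}
 \bbP^{\alpha\beta}\bigl(|H(u)-\bbE^{\alpha\beta}H(u)|\ge\lambda\bigr)\le2e^{-2\lambda^2/T}.
\end{equation}
\end{thm}

Write $\cH^-:=\cH^{00}$, $\cH^+:=\cH^{11}$, and $\cN:=\{u:\cH^-(u)<\cH^+(u)\}$.

\begin{thm}[Properties of the limit shapes]\label{thm:prop}
The following hold for every hexagon and every $r<1$.
\begin{enumerate}[(a)]
\item (Extremality) For every $\delta>0$ there is $\kappa>0$ such that, for all large $n$ and all $\bfm$,
\[
 \bbP_\bfm\bigl(\cH^--\delta\le H_n\le\cH^++\delta\text{ everywhere}\bigr)\ge1-e^{-\kappa n^2}.
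\]
\item (Nondegeneracy) The set $\cN$ is nonempty.
\item (Slopes) The gradient of each $\cH^{\alpha\beta}$ lies on the hyperbola \eqref{eq:hyperbola} almost everywhere in $\cN$.
\end{enumerate}
\end{thm}

The density of one measure $\bbP_\bfm$ with respect to another is at most $q^{-2c}$. Hence part~(a) says that $\cH^-$ and $\cH^+$ are the smallest and the largest profiles that cost nothing at order $n^2$. In other words, $\cN$ is exactly the set on which the leading-order free energy leaves the height undetermined. Theorem~\ref{thm:main} and part~(b) therefore disprove the conjecture.

\subsection{General entry and exit directions}

Let $Z^{\alpha\beta}$ be the partition functions defined after \eqref{eq:weight}, and let $\pi_\bfm^{\alpha\beta}$ be the probability vector proportional to $q^{\alpha m_1+\beta m_2}Z^{\alpha\beta}$.

\begin{thm}\label{thm:general}
The following hold for every hexagon and every $r<1$.
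\begin{enumerate}[(a)]
\item (At most four limits) For all $\bfm$,
\[
 \frac14\sum_{\alpha,\beta}\pi^{\alpha\beta}_\bfm\,\bbP^{\alpha\beta}\le\bbP_\bfm\le4\sum_{\alpha,\beta}\pi^{\alpha\beta}_\bfm\,\bbP^{\alpha\beta}.
\]
In particular, for any sequence $\bfm(n)$, every subsequential limit law of $H_n$ is supported on the functions $\cH^{\alpha\beta}$.
\item (Typical directions) Let $\ell_n\to\infty$. One can discard $O(n\ell_n)$ of the $(c+1)^2$ values of $\bfm$ so that $\max_{\alpha,\beta}\pi_\bfm^{\alpha\beta}\ge1-3q^{\ell_n}$ for all the others. For these, $H_n$ is close to a single deterministic shape with probability tending to one.
\item (Critical directions) There is a sequence $\bfm(n)$ for which every subsequential limit law of $H_n$ gives $\cH^-$ a mass between $r/(1+r)$ and $1/(1+r)$.
\end{enumerate}
\end{thm}

Part~(c) shows that \eqref{eq:conc} is not a general property of Dirichlet data. We treat only hexagons, and we do not determine the law of the fluctuations.

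The measure $\bbP^{00}$ is also the law of geometric last passage percolation in an $a\times b$ rectangle, conditioned on the passage time being at most $c$. If $c$ is macroscopically larger than the typical passage time, the conditioning is negligible, and the existence of $\cH^{00}$ and $\cH^{11}$ follows from the classical law of large numbers \cite{Sep97,Joh00}. If $c$ is macroscopically smaller, the conditioning event has probability $e^{-\Theta(n^2)}$. This is the lower tail regime, in which \cite{BGS19} studied the delocalization of geodesics, and Theorem~\ref{thm:main} gives a conditional limit shape there.

\subsection{Proof strategy and organization of the paper}

The main idea comes from Baik, Liao, and Liu \cite{BLL26}. They showed that the Bethe wave function of periodic TASEP, evaluated at an arbitrary profile, is a Fredholm determinant in which the profile enters only through the hitting time of a random walk \cite[Theorem~5.8]{BLL26}. In the scaling limit, it is a relative determinant of the kernel of paths that never hit the profile \cite[Section~3.1]{BLL26}. Hitting kernels of this kind originate in \cite{MQR21}.

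We prove a representation of the same type for the five-vertex partition functions on the two sides of a cut (Theorem~\ref{thm:hitting}), and then read each determinant as a sum over nonintersecting walks. The profile along the cut becomes the middle line of a line ensemble. Unlike the five-vertex model, this ensemble is monotone. A neutral region is a macroscopic gap in the ensemble, and in the gap the middle line solves a double obstacle problem. No theorem of \cite{BLL26} is used as an input.

Several other ingredients are borrowed. The rank-one computation behind Theorem~\ref{thm:hitting} is modeled on \cite{NQR20}. Growth models as \emph{extreme} lines of nonintersecting ensembles are classical; see \cite{Joh03,BF14}. The martingale argument is that of \cite{CEP96}, and the resampling arguments are in the spirit of \cite{CH14}. The explicit formulas are obtained by the tangent method of \cite{CS16}, which was made rigorous for the ice model in \cite{Agg20b}.

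Section~\ref{sec:formulas} states the explicit formulas. Section~\ref{sec:rectangle} replaces the hexagon by a rectangle, and Section~\ref{sec:hitting} proves the hitting-time representation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:prop} and~\ref{thm:general} in Section~\ref{sec:properties}. Section~\ref{sec:explicit} derives the formulas of Section~\ref{sec:formulas}.

\section{Formulas for the limit shapes}\label{sec:formulas}

The smallest and largest possible heights at $u=(I,J)$ are
\[
 \underline H(u)=\max(0,I-a,J-b),\qquad \overline H(u)=\min(c,I,J).
\]
Let $\chi_u(y)$ be the point of $[\underline H(u),\overline H(u)]$ closest to $y$. We use the same notation on the limiting hexagon. In Section~\ref{sec:main} we construct functions $\fh^{\alpha\beta}$ on $[0,\sA]\times[0,\sB]$ such that
\begin{equation}\label{eq:clip}
 \cH^{\alpha\beta}(u)=\chi_u\bigl(\fh^{\alpha\beta}(u)\bigr).
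\end{equation}
The linear functions with slope on the hyperbola are
\[
 \Pi_w(I,J):=\frac{w}{1+w}\,I+\frac{q}{w+q}\,J,\qquad w\in[0,\infty].
\]

\begin{thm}[Small $r$]\label{thm:sub}
Set $\mathsf z:=(\sA,\sB)$ and assume that $\min_w\Pi_w(\mathsf z)<\sfc$. Let $w_*$ be the larger root of $\Pi_w(\mathsf z)=\sfc$, and let $\Lambda:=\partial_w\Pi_w|_{w=w_*}$. Then
\[
 \fh^{00}(u)=\min_w\Pi_w(u),\qquad \fh^{11}(u)=\sfc-\fh^{00}(\mathsf z-u),\qquad
 \fh^{01}(u)=\begin{cases}\fh^{00}(u),&\Lambda(u)\le0,\\ \Pi_{w_*}(u),&0\le\Lambda(u)\le\Lambda(\mathsf z),\\ \fh^{11}(u),&\Lambda(u)\ge\Lambda(\mathsf z).\end{cases}
\]
The function $\fh^{10}$ is obtained by exchanging the roles of the two coordinates.
\end{thm}

For $\sa=\sfb$, the assumption reads $r<\sfc/(2\sa+\sfc)$, which is $r<1/3$ for the regular hexagon. We now turn to the opposite case.

\begin{defn}
Let $\sa=\sfb$ and $\sfc/(2\sa+\sfc)<r<1$. Define $\theta\in(0,\pi)$ by
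\begin{equation}\label{eq:theta}
 \sin^2\frac\theta2=\frac{(1-r)^2\,\sfc\,(2\sa+\sfc)}{4r\sa^2}.
\end{equation}
For $v>0$, set
\begin{equation}\label{eq:Pv}
 P_v(I,J):=\frac\sfc2+\Bigl(I-\frac\sA2\Bigr)\frac{rv}{1+rv}+\Bigl(J-\frac\sA2\Bigr)\frac r{v+r}
 +\frac{r\sa\,(1-v)\sqrt{v^2+2v\cos\theta+1}}{2(1+rv)(v+r)},
\end{equation}
and let $\cS(u):=\{P_v(u):v>0,\ \partial_vP_v(u)>0\}$.
\end{defn}

\begin{thm}[Large $r$]\label{thm:super}
Let $\sa=\sfb$ and $\sfc/(2\sa+\sfc)<r<1$. For $u=(I,J)\in[0,\sA]^2$, write $u^*:=(J,I)$. At most one of $\cS(u)$ and $\cS(u^*)$ is nonempty, and the following hold for all $\alpha,\beta$.
\begin{enumerate}[(a)]
\item If $\cS(u)\neq\varnothing$, then $\fh^{\alpha0}(u)=\inf\cS(u)$ and $\fh^{\alpha1}(u)=\sup\cS(u)$.
\item If $\cS(u^*)\ne\varnothing$, then $\fh^{0\beta}(u)=\inf\cS(u^*)$ and $\fh^{1\beta}(u)=\sup\cS(u^*)$.
\item If both sets are empty, then the four values $\fh^{\alpha\beta}(u)$ coincide.
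\end{enumerate}
\end{thm}

Thus, in the neutral regions the limit shapes are envelopes of the planes \eqref{eq:Pv}, truncated by \eqref{eq:clip}. In the repulsive region they are given by the variational problem of \cite{dGKW21}. The critical value $r^2=1/9$ also occurs in the periodically weighted lozenge tilings of \cite{CDKL20}, which are closely related to the line ensembles used below.

\section{From the hexagon to a rectangle}\label{sec:rectangle}

\subsection{Plane partitions}

Translate path $x$ by $-(x-1,x-1)$, so that it goes from $(0,b)$ to $(a,0)$. For $1\le j\le b$, let $y_x(j)$ be the abscissa of its vertical step from ordinate $j$ to ordinate $j-1$. The original paths are disjoint if and only if $y_x(j)\le y_{x+1}(j)$ for all $x,j$. Hence
\[
 G(i,j):=\#\{x:y_x(j)<i\},\qquad 1\le i\le a,\quad 1\le j\le b,
\]
ranges over all arrays with values in $\{0,\dots,c\}$ that are nondecreasing in $i$ and $j$. For such $i,j$ and $1\le x\le c$,
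\begin{equation}\label{eq:GH}
 G(i,j)\ge x\iff H(i+x-1,j+x-1)\ge x.
\end{equation}
Put $G(0,j)=G(i,0)=0$, and define
\[
 \omega(i,j):=G(i,j)-\max\bigl(G(i-1,j),G(i,j-1)\bigr),\qquad N(G):=\sum_{i,j}\omega(i,j).
\]
Then $G$ is the array of last passage times of $\omega$; compare \cite{Yel21}. The number $\omega(i,j)$ counts the translated paths that turn from down to right at $(i-1,j-1)$.

The two types of corners alternate along a prolonged path. Thus $\bbP_\bfm$ is proportional to $q$ raised to the number of down-right corners. Path $x$ has such a corner at its first vertex exactly when $x>\max(m_1,G(1,b))$, and at its last vertex exactly when $x>\max(m_2,G(a,1))$. Therefore,
\begin{equation}\label{eq:weight}
 \bbP_\bfm(G)\propto q^{N(G)-\max(m_1,G(1,b))-\max(m_2,G(a,1))},\qquad
 \bbP^{\alpha\beta}(G)=\frac{q^{N(G)-\alpha G(1,b)-\beta G(a,1)}}{Z^{\alpha\beta}},
\end{equation}
where $Z^{\alpha\beta}$ is the normalizing constant.

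\subsection{The rectangle model}

A \emph{height function} on $\{0,\dots,A\}\times\{0,\dots,B\}$ is an integer-valued function $h$ whose increments in the directions $(1,0)$, $(0,1)$, and $(1,1)$ belong to $\{0,1\}$. Give each unit square the weight
\[
 \varpi:=\begin{cases}1-q,&h_{\rm SW}=h_{\rm NW}=h_{\rm SE}=h_{\rm NE},\\ q,&h_{\rm SW}=h_{\rm NW}=h_{\rm SE}=h_{\rm NE}-1,\\ 1,&\text{otherwise.}\end{cases}
\]

\begin{defn}
For $x,x'\in\{0,\dots,c\}$, let $\bbQ^{x,x'}$ be the probability measure proportional to $q^{-h(0,0)}\prod\varpi$ on the height functions satisfying $0\le h\le c$, $h(0,B)=x$, and $h(A,0)=x'$.
\end{defn}

\begin{prop}\label{prop:clip}
If $h$ has law $\bbQ^{\alpha c,\beta c}$, then the function $u\mapsto\chi_u(h(u))$ on the hexagon has the law of $H$ under $\bbP^{\alpha\beta}$.
\end{prop}

\begin{proof}
The inequalities $H(u)\ge x$ that occur in \eqref{eq:GH} are exactly those with $\underline H(u)<x\le\overline H(u)$. It is therefore enough to define $G$ by \eqref{eq:GH} with $h$ in place of $H$, and to show that $G$ has law $\bbP^{\alpha\beta}$.

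Let $N_\pm$ count the squares on which the mixed second difference of $h$ is $\pm1$. There are $N_+$ squares of weight $q$, and $N_+-N_-=h(A,B)+h(0,0)-x-x'$. Hence the rotation $h\mapsto c-h(A-\cdot,B-\cdot)$ maps $\bbQ^{0,0}$ to $\bbQ^{c,c}$. It also maps $\bbP^{00}$ to $\bbP^{11}$. The reflection $I\leftrightarrow J$ exchanges $a$ with $b$ and $\alpha$ with $\beta$ in both models. Two cases remain.

\emph{The case $(0,0)$.} This is the known correspondence between Bernoulli matching and geometric last passage percolation; see \cite{PS08}. Let $\xi_{I,J}$ be independent Bernoulli variables of mean $q$. Define $h$ on the quadrant by zero boundary values and
\begin{equation}\label{eq:matching}
 h(I,J)=\max\bigl(h(I-1,J),\,h(I,J-1),\,h(I-1,J-1)+\xi_{I,J}\bigr).
\end{equation}
Then $\bbQ^{0,0}$ is the law of $h$ conditioned on $h(A,B)\le c$. Use \eqref{eq:GH} for all $x\ge1$ to define $G$. If
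\[
 \max\bigl(G(i-1,j),G(i,j-1)\bigr)\le x\le G(i,j),
\]
then the three values of $h$ on the right side of \eqref{eq:matching} at $(I,J)=(i+x,j+x)$ all equal $x$. So $G(i,j)\ge x+1$ if and only if $\xi_{i+x,j+x}=1$. Reveal the entries of $G$ in order of $i+j$. The variables examined for $(i,j)$ lie on the diagonal $I-J=i-j$, strictly beyond those examined for $(i-1,j-1)$. Hence the $\omega(i,j)$ are independent, and equal $k$ with probability $(1-q)q^k$. The condition $h(A,B)\le c$ is $G(a,b)\le c$, which gives $\bbP^{00}$.

\emph{The case $(0,1)$.} Here $h=0$ on the left side and $h=c$ on the right side. For $1\le x\le c$ and $1-x\le j\le B+1-x$, define $y_x(j)\in\{0,\dots,a\}$ by
\[
 h(I,j+x-1)\ge x\iff I\ge y_x(j)+x,
\]
and put $y_0:=0$ and $y_{c+1}:=a$. For $1\le j\le b$ this agrees with the earlier notation. The constraints on $h$ become $y_{x-1}(j)\le y_x(j)\le y_x(j-1)$. Counting the squares of weights $q$ and $1-q$ at each level gives
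\[
 \prod\varpi=\prod_{x=1}^c\prod_{j=2-x}^{B+1-x}q^{\one[y_x(j)<y_x(j-1)]}\ \prod_{x=0}^c\prod_{j=1-x}^{B-x}(1-q)^{y_{x+1}(j)-y_x(j)}.
\]
Sum out the variables with $j>b$, in decreasing order of $j$ and then of $x$. Each sum has the form
\[
 \sum_{y=y_{x-1}(j)}^{y_x(j-1)}q^{\one[y<y_x(j-1)]}(1-q)^{y-y_{x-1}(j)}=1.
\]
Sum out the variables with $j\le0$, in increasing order of $j$ and then of $x$, using
\[
 \sum_{y=y_x(j+1)}^{y_{x+1}(j)}q^{\one[y>y_x(j+1)]}(1-q)^{y_{x+1}(j)-y}=1.
\]
The remaining factors $1-q$ multiply to $(1-q)^{ab}$. The remaining factors $q$ count the down-right corners at ordinates $1,\dots,b-1$, and there are $N(G)-G(a,1)$ of them.
\end{proof}

\section{A hitting-time representation for the height along a cut}\label{sec:hitting}

\subsection{Random walks and hitting times}

A \emph{cut} is a path $\gamma=(\gamma(0),\dots,\gamma(T))$ from $(0,B)$ to $(A,0)$ with steps $(1,0)$ and $(0,-1)$. The cuts through $(0,0)$ and $(A,B)$ are denoted by $\gsw$ and $\gne$. A \emph{trajectory} along $\gamma$ is a function $g:\{0,\dots,T\}\to\bbZ$ whose increments lie in $\{0,1\}$ at horizontal steps of $\gamma$ and in $\{0,-1\}$ at vertical steps. Its weight is
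\[
 \wt(g):=q^{\#\{t\,:\,g(t+1)=g(t)-1\}}.
\]
The restriction $h|_\gamma$ of a height function is a trajectory.

\begin{defn}
Let $S$ be the random walk along $\gamma$ that moves up with probability $1/2$ at each horizontal step, moves down with probability $q/(1+q)$ at each vertical step, and otherwise stays. For a trajectory $g$, define the hitting times
\[
 \tau^-:=\inf\{t:S_t\ge g(t)\},\qquad \tau^+:=\inf\{t:S_t\le g(t)\},
\]
and the no-hit kernels $Q_g^\pm(y,y'):=2^A(1+q)^B\,\bbP_{S_0=y}(S_T=y',\ \tau^\pm=\infty)$. For $M\ge1$, set
\[
 D^-_\gamma(g):=\det\bigl[Q^-_g(-k,-l)\bigr]_{k,l=1}^M,\qquad
 D^+_\gamma(g):=\det\bigl[Q^+_g(c+k,c+l)\bigr]_{k,l=1}^M.
\]
\end{defn}

Thus $Q_g^-(y,y')$ is the total weight of the trajectories from $y$ to $y'$ that stay strictly below $g$, and $Q_g^+$ is the analogous weight above $g$. By the Lindstr\"om--Gessel--Viennot lemma, each determinant is the total weight of $M$ nonintersecting such trajectories. In particular, it is nonnegative.

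Fix $x,x'\in\{0,\dots,c\}$. On all height functions with $h(0,B)=x$ and $h(A,0)=x'$, without the restriction $0\le h\le c$, define the probability measure
\begin{equation}\label{eq:QM}
 \bbQ_M^{x,x'}(h)\propto\wt(h|_{\gsw})\,D^-_{\gsw}(h|_{\gsw})\,D^+_{\gne}(h|_{\gne})\prod\varpi.
\end{equation}

\begin{thm}\label{thm:hitting}
Let $M\ge1$ and $x,x'\in\{0,\dots,c\}$.
\begin{enumerate}[(a)]
\item For every cut $\gamma$, the sum of the right side of \eqref{eq:QM} over all $h$ with $h|_\gamma=g$ equals $\wt(g)D^-_\gamma(g)D^+_\gamma(g)$.
\item Under $\bbQ_M^{x,x'}$, the profile $h|_\gamma$ has the law of $g_0$ in the ensemble of trajectories
\begin{equation}\label{eq:ensemble}
 g_{-M}\ge\dots\ge g_0\ge\dots\ge g_M
\end{equation}
with probability proportional to $\prod_k\wt(g_k)$. Here $g_0$ goes from $x$ to $x'$, the lines with $k>0$ go from $0$ to $0$, and the lines with $k<0$ go from $c$ to $c$.
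\item The measure $\bbQ^{x,x'}$ is $\bbQ_M^{x,x'}$ conditioned on $\{0\le h\le c\}$. This event has probability at least $1-2\cdot4^Tr^M$.
\end{enumerate}
\end{thm}

\subsection{Two lemmas}

\begin{lm}\label{lm:flip}
Let $\gamma$ and $\gamma'$ differ at one square, with $\gamma$ passing through its southwest corner and $\gamma'$ through its northeast corner. For trajectories $g$ along $\gamma$ and $g'$ along $\gamma'$, let $\varpi(g,g')$ be the weight of the square if $g$ and $g'$ agree at the common vertices and together form a height function on the square. Let it be zero otherwise. Then
\[
 \sum_g\wt(g)D^-_\gamma(g)\,\varpi(g,g')=\wt(g')D^-_{\gamma'}(g'),\qquad
 \sum_{g'}\varpi(g,g')\,D^+_{\gamma'}(g')=D^+_\gamma(g).
\]
\end{lm}

\begin{proof}
Fix the values at the common vertices. Each no-hit kernel is a product of three kernels, corresponding to the steps before the square, the two steps along it, and the steps after it. Only the middle factor varies. Let $K^\pm$ be this factor when the walk is not killed at the intermediate time. Horizontal and vertical steps commute, so $K^\pm$ is the same for $\gamma$ and $\gamma'$.

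Suppose first that $h_{\rm NW}\ne h_{\rm SE}$. Then $h_{\rm SW}$ is the smaller of these values, $h_{\rm NE}$ is the larger, $\varpi=1$, and $\wt(g)=\wt(g')$. A walk that is strictly on one side of the profile at both ends of the two steps is on that side at the intermediate time too. So the middle factor is $K^\pm$ for both cuts, and the identities hold.

Suppose now that $h_{\rm NW}=h_{\rm SE}=p$. Killing at the intermediate time removes at most one trajectory, which starts and ends at $p\pm1$. The middle factor is therefore $K^\pm-\varepsilon E^\pm$, where $E^\pm$ is the projection onto the site $p\pm1$ and $\varepsilon$ is the weight of the removed trajectory. The values are as follows.
\[
\begin{array}{c|cc|cc}
 &h_{\rm SW}=p&h_{\rm SW}=p-1&h_{\rm NE}=p&h_{\rm NE}=p+1\\\hline
 \varepsilon\text{ for }Q^-&0&1&q&0\\
 \varepsilon\text{ for }Q^+&q&0&0&1\\
 \text{factor in }\wt&1&q&1&q
\end{array}
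\]
Since $E^\pm$ has rank one, the determinant is an affine function $d^\pm(\varepsilon)$. The pairs $(h_{\rm SW},h_{\rm NE})=(p,p)$, $(p,p+1)$, and $(p-1,p)$ have weights $1-q$, $q$, and $1$. The first identity at $h_{\rm NE}=p$ and the second at $h_{\rm SW}=p$ both read
\[
 (1-q)\,d^\pm(0)+q\,d^\pm(1)=d^\pm(q).
\]
In the two other cases, both sides equal $q\,d^-(0)$ and $d^+(0)$, respectively.
\end{proof}

Consider any finite ordered family of trajectories $g=(g_k(t))$ on a time interval. For arrays $\phi\le\psi$ with values in $\bbZ\cup\{\pm\infty\}$, let $\nu_{\phi,\psi}$ be the probability measure proportional to $\prod_k\wt(g_k)$ on $\{\phi\le g\le\psi\}$, whenever this set is finite and nonempty. Prescribed values correspond to entries where $\phi=\psi$.

\begin{lm}\label{lm:monotone}
\begin{enumerate}[(a)]
\item If $\phi\le\phi'$ and $\psi\le\psi'$, then $\nu_{\phi',\psi'}$ stochastically dominates $\nu_{\phi,\psi}$.
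\item In the ensemble \eqref{eq:ensemble}, for all $k,t$ and every nondecreasing $1$-Lipschitz function $\varphi$,
\[
 \bbP\bigl(|\varphi(g_k(t))-\bbE\varphi(g_k(t))|\ge\lambda\bigr)\le2e^{-2\lambda^2/T}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
Ordered families of trajectories are closed under pointwise maximum and minimum, and the logarithm of the weight is linear in $g$. Hence
\[
 \nu_{\phi',\psi'}(g\vee g')\,\nu_{\phi,\psi}(g\wedge g')\ge\nu_{\phi',\psi'}(g')\,\nu_{\phi,\psi}(g),
\]
and (a) is Holley's inequality, in the form given by the four functions theorem \cite{AD78}.

For (b), reveal $g_k(1),g_k(2),\dots$ one at a time. At each step there are at most two possible values, and they differ by one. The two resulting sets of prescribed values satisfy $\phi\le\phi'\le\phi+1$. By (a) and the invariance of the weight under $g\mapsto g+1$, the two conditional expectations of $\varphi(g_k(t))$ differ by at most one. The Azuma--Hoeffding inequality gives the result.
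\end{proof}

\subsection{Proof of Theorem~\ref{thm:hitting}}

Part~(a) follows by applying the first identity of Lemma~\ref{lm:flip} to the squares between $\gsw$ and $\gamma$, and the second to the squares between $\gamma$ and $\gne$. Part~(b) follows from (a) and the Lindstr\"om--Gessel--Viennot lemma, since the trajectories $g_k-k$ are nonintersecting exactly when \eqref{eq:ensemble} holds.

A trajectory along $\gsw$ is first nonincreasing and then nondecreasing. If its endpoints are negative, it never hits a nonnegative profile. Thus $D^-_{\gsw}$ is a positive constant on $\{h\ge0\}$. Likewise, $D^+_{\gne}$ is a positive constant on $\{h\le c\}$. Since $\wt(h|_{\gsw})=q^{x-h(0,0)}$, the first claim of (c) follows.

To bound the probability that $h(0,0)<0$, take $\gamma=\gsw$ and lower all the endpoints in \eqref{eq:ensemble} to $0$. By Lemma~\ref{lm:monotone}, this increases the probability. The numbers $-g_M(B)\ge\dots\ge-g_{-M}(B)$ are now the columns of a partition $\lambda$, whose law is proportional to
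\[
 q^{|\lambda|}s_\lambda(1^A)s_\lambda(1^B)\,\one[\lambda_1\le2M+1],
\]
and the event in question is $\lambda_1>M$. By the RSK correspondence \cite{Joh00}, $\lambda_1$ is the last passage time of an $A\times B$ array of independent geometric variables $\omega$ with parameter $q$, conditioned to be at most $2M+1$. Removing the conditioning increases the probability again. There are at most $2^T$ paths, each has at most $T$ sites, and $\bbE r^{-\omega}=1+r\le2$. So the probability is at most $4^Tr^M$. The event $h(A,B)>c$ is treated in the same way along $\gne$. \qed

\section{Proof of Theorem~\ref{thm:main}: Existence of the limit shapes}\label{sec:main}

We first prove \eqref{eq:conc}. Choose a cut through $u$, apply Lemma~\ref{lm:monotone}(b) with $k=0$ and $\varphi=\chi_u$, and let $M\to\infty$. The bound follows from Theorem~\ref{thm:hitting} and Proposition~\ref{prop:clip}.

It remains to prove convergence. From now on $M=\lceil Kn\rceil$, where $K$ is a constant such that $4^Tr^M\to0$. Fix a macroscopic cut $\gamma:[0,\sT]\to[0,\sA]\times[0,\sB]$ made of finitely many horizontal and vertical segments, parametrized by arc length. We approximate it by lattice cuts with the same number of segments, and write $\bar g_k(t):=g_k(\lfloor nt\rfloor\wedge T)/n$. The endpoints $x,x'$ of $g_0$ may depend on $n$ arbitrarily. A Lipschitz function is \emph{admissible} if its slope lies in $[0,1]$ on the horizontal segments and in $[-1,0]$ on the vertical ones.

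\subsection{The two obstacles}

We use the following form of the variational principle for lozenge tilings \cite{CKP01}; see \cite[Lectures~5--8]{Gor21}. Suppose that tileable domains converge after rescaling to a polygon, and that their boundary heights converge uniformly. Let $\mathcal A$ be the compact convex set of Lipschitz extensions of the limiting boundary heights whose gradients lie in the triangle of allowed slopes. Then, for $\Phi\in\mathcal A$, the number of tilings whose rescaled height is within $\delta$ of $\Phi$ is
\begin{equation}\label{eq:CKP}
 \exp\bigl(n^2(\Ent(\Phi)+o(1))\bigr),\qquad \Ent(\Phi):=\iint\sigma(\nabla\Phi),
\end{equation}
as $n\to\infty$ and then $\delta\to0$. The functional $\Ent$ is upper semicontinuous. In terms of the three lozenge densities,
\[
 \sigma=-\frac1\pi\sum_{i=1}^3\int_0^{\pi p_i}\log(2\sin s)\,ds.
\]
This function is continuous and concave. It is smooth and strictly concave in the open triangle, and zero on its sides. Its inward derivative is $+\infty$ at every point in the relative interior of a side.

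\begin{lm}\label{lm:unique}
For every continuous linear functional $\mathcal L$, the functional $\Ent+\mathcal L$ has a unique maximizer in $\mathcal A$.
\end{lm}

\begin{proof}
A maximizer exists by compactness. Suppose that $\Phi_1\ne\Phi_2$ are maximizers, and let $\Phi$ be their average, which is also a maximizer. The set $E$ on which $\Phi_1\ne\Phi_2$ and $\nabla\Phi_1\ne\nabla\Phi_2$ has positive measure. By strict concavity, $\nabla\Phi$ lies in the relative interior of a side almost everywhere on $E$.

Let $p\in E$ be a density point. Take the affine function with value $\Phi(p)$ at $p$ and slope at the center of the triangle, and let $\Phi_0\in\mathcal A$ be the pointwise median of this function, $\Phi_1$, and $\Phi_2$. Then $\Phi_0$ equals the affine function near $p$. The quotient
\[
 \varepsilon^{-1}\bigl[\sigma\bigl((1-\varepsilon)\nabla\Phi+\varepsilon\nabla\Phi_0\bigr)-\sigma(\nabla\Phi)\bigr]
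\]
is bounded below by concavity, and it tends to $+\infty$ on a set of positive measure as $\varepsilon\downarrow0$. By Fatou's lemma, $\Phi$ is not a maximizer, a contradiction.
\end{proof}

\begin{prop}\label{prop:obstacles}
There are admissible functions $L^-\le L^+$, independent of the endpoints of $g_0$, with the following properties.
\begin{enumerate}[(a)]
\item For every $\delta>0$ there is $\kappa>0$ such that, for large $n$, we have $L^--\delta\le\bar g_0\le L^++\delta$ with probability at least $1-e^{-\kappa n^2}$.
\item There are positive integers $k_n=o(n)$ such that $\bar g_{k_n},\bar g_{2k_n}\to L^-$ and $\bar g_{-k_n},\bar g_{-2k_n}\to L^+$, uniformly in probability.
\end{enumerate}
In particular, $L^-=0$ and $L^+=\sfc$ at $t=0$ and $t=\sT$.
\end{prop}

\begin{proof}
Let $d(t)$ be the number of vertical steps up to time $t$, and let $\mathsf d$ be its scaling limit. The paths $X_k(t):=g_k(t)-k+d(t)$ are nonintersecting and have steps $0$ and $1$. They form a lozenge tiling, with height function
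\[
 \Phi(t,y):=\#\{k:X_k(t)\ge y\}-M-1
\]
on $[0,T]\times[-M-1,M+c+T+1]$. The rescaled boundary heights converge. Their limit does not depend on the endpoints of $g_0$, since one path changes the height by at most one.

Up to a constant, the logarithm of $\prod_k\wt(g_k)$ is a linear combination of the sums $\sum_y\Phi(t,y)$ at the finitely many times where a segment of the cut ends. After division by $n^2$, it is asymptotically a continuous linear functional $\mathcal L$ of the rescaled height $\Phi_n$. Let $\Phi^*$ be the maximizer from Lemma~\ref{lm:unique}. By \eqref{eq:CKP} and compactness, for every $\varepsilon>0$ the probability that $\|\Phi_n-\Phi^*\|_\infty>\varepsilon$ is exponentially small in $n^2$.

For $|\eta|<K$, set $f^\eta(t):=\max\{y:\Phi^*(t,y)\ge\eta\}-\mathsf d(t)$. These functions are admissible, because $\Phi^*(t+s,y)\ge\Phi^*(t,y)\ge\Phi^*(t+s,y+s)$ for $s\ge0$. They are nonincreasing in $\eta$. Define the uniform limits
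\[
 L^-:=\lim_{\eta\downarrow0}f^\eta,\qquad L^+:=\lim_{\eta\uparrow0}f^\eta.
\]
If $\|\Phi_n-\Phi^*\|_\infty\le\varepsilon$, then $f^{k/n+\varepsilon}\le\bar g_k-k/n\le f^{k/n-\varepsilon}$, up to $O(1/n)$. Taking $k=0$ gives (a). For (b), choose $\varepsilon_n\to0$ so slowly that $\|\Phi_n-\Phi^*\|_\infty\le\varepsilon_n$ with probability tending to one, and set $k_n:=\lceil2n\varepsilon_n\rceil$.
\end{proof}

\subsection{The obstacle problem}

A \emph{free line} with parameter $w\in[0,\infty]$ is a function of the form $t\mapsto\Pi_w(\gamma(t))+\mathrm{const}$. Its slope is $w/(1+w)$ on horizontal segments and $-q/(w+q)$ on vertical ones. Both slopes are strictly increasing in $w$ and cover the admissible range. Hence the difference of two free lines is constant or strictly monotone. Also, for an admissible function $f$ and an interval, exactly one free line agrees with $f$ at both ends. We call it the \emph{chord}.

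\begin{defn}
An admissible function $f$ is \emph{convex at $t$} if, for all small $\varepsilon>0$, $f(t)$ is at most the value at $t$ of its chord on $[t-\varepsilon,t+\varepsilon]$. It is \emph{concave at $t$} if the reverse inequality holds. A \emph{string} on an interval is an admissible function with $L^-\le f\le L^+$ that is convex at every interior point where $f>L^-$, and concave at every interior point where $f<L^+$.
\end{defn}

\begin{lm}\label{lm:comparison}
\begin{enumerate}[(a)]
\item If $f_1,f_2$ are strings on $[s,s']$ and $f_1-f_2\le\delta$ at both ends, where $\delta\ge0$, then $f_1-f_2\le\delta$ on $[s,s']$. In particular, a string is determined by its endpoints.
\item If $f$ is convex and concave at every point of $(s,s')$, then it is a free line on $[s,s']$.
\item If $f$ is concave at every point of $(s,s')$ and equals a free line $\ell$ near $s'$, then $f\le\ell$ on $[s,s']$. The reverse inequality holds for convex $f$.
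\end{enumerate}
\end{lm}

\begin{proof}
Suppose that $f_1$ is convex and $f_2$ is concave at an interior point $t$. We claim that $t$ is not the first point at which $f_1-f_2$ attains its maximum. Otherwise, the difference of the two chords on $[t-\varepsilon,t+\varepsilon]$ would be less than the maximum at the left end and at most the maximum at the right end. It would then be less than the maximum at $t$. But at $t$ it is at least $f_1(t)-f_2(t)$.

If (a) fails, the first maximizer is interior, and there $L^-\le f_2<f_1\le L^+$. This contradicts the claim. For (b), apply the claim to $f$ and its chord on $[s,s']$, in both orders. For (c), if $f(s_0)>\ell(s_0)$, then the first maximizer of $\ell-f$ on $[s_0,s']$ is interior, which is again a contradiction.
\end{proof}

\subsection{Convergence of a single line}

To find the position of one line inside the gap, we need to know that $o(n)$ nonintersecting walks stay together. We deduce this from a fact about tableaux, which is used again in Section~\ref{sec:properties}.

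\begin{lm}\label{lm:tableau}
Let $\lambda$ be a partition with at most $k$ parts and $\lambda_1\le D$. Let $X$ be the number of ones in a uniform semistandard tableau of shape $\lambda$ with entries at most $k$. Then $\bbP(X=\lambda_1)$ and $\bbP(X=\lambda_k)$ are at least $\binom{D+k}{k}^{-1}$.
\end{lm}

\begin{proof}
By the symmetry of $s_\lambda$ and the branching rule, $X$ has the law of $|\lambda|-|\mu|$, where $\mu$ interlaces $\lambda$ and has probability $s_\mu(1^{k-1})/s_\lambda(1^k)$. For $\mu=(\lambda_2,\dots,\lambda_k)$, the Weyl dimension formula evaluates this probability as
\[
 \prod_{j=2}^k\frac{j-1}{\lambda_1-\lambda_j+j-1}\ge\binom{D+k}{k}^{-1}.
\]
The choice $\mu=(\lambda_1,\dots,\lambda_{k-1})$ gives the other bound.
\end{proof}

\begin{lm}\label{lm:free}
Let $\ell$ be a free line on $[s,s']$ with parameter $w\in(0,\infty)$, and let $k=o(n)$. There is a random ordered family of $k$ trajectories on $[ns,ns']$, all started at $\lfloor n\ell(s)\rfloor$, with the following properties. Given the terminal values, its law is proportional to $\prod\wt$. After rescaling, all the trajectories converge to $\ell$, uniformly in probability.
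\end{lm}

\begin{proof}
We use the noncolliding Bernoulli walks of \cite{KOR02}. Let $p_t=w/(1+w)$ at horizontal steps and $p_t=w/(w+q)$ at vertical steps. Let $\lambda(t)$ be the Markov chain on partitions with at most $k$ parts that starts from the empty partition and moves from $\lambda$ to $\mu$ with probability
\[
 p_t^{|\mu|-|\lambda|}(1-p_t)^{k-|\mu|+|\lambda|}\,\frac{s_\mu(1^k)}{s_\lambda(1^k)},
\]
provided that $\mu_i-\lambda_i\in\{0,1\}$ for all $i$. These probabilities sum to one by the Pieri rule. The trajectories are $\lambda_i(t)-d(t)$ plus a constant, and the first property is immediate.

The Pieri rule also gives
\[
 \bbE\,\frac{s_{\lambda(t)}(y,1^{k-1})}{s_{\lambda(t)}(1^k)}=\prod_{t'}(1-p_{t'}+p_{t'}y),
\]
where the product is over the steps taken. So the variable $X$ of Lemma~\ref{lm:tableau}, for the random shape $\lambda(t)$, is a sum of independent Bernoulli variables. By that lemma and Hoeffding's inequality, the probability that $\lambda_1(t)$ or $\lambda_k(t)$ differs from $\sum_{t'}p_{t'}$ by at least $\delta n$ is at most $4\binom{T+k}{k}e^{-2\delta^2n^2/T}$. The binomial coefficient is $e^{o(n)}$, so a union bound over $t$ completes the proof.
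\end{proof}

\begin{prop}\label{prop:string}
Let $|j_n|\le k_n$, and suppose that the endpoints of $\bar g_{j_n}$ converge. Then $\bar g_{j_n}$ converges, uniformly in probability, to the string with the limiting endpoints. In particular, $L^-$ is the string from $0$ to $0$, and $L^+$ is the string from $\sfc$ to $\sfc$.
\end{prop}

\begin{proof}
Along a subsequence, $\bbE\bar g_{j_n}$ converges uniformly to an admissible function $f$. By Lemma~\ref{lm:monotone}(b), $\bar g_{j_n}\to f$ uniformly in probability. By Proposition~\ref{prop:obstacles}(b), $L^-\le f\le L^+$. In view of Lemma~\ref{lm:comparison}(a), it is enough to show that $f$ is a string.

Suppose that $f(t)>L^-(t)$. On a short interval $[s,s']$ around $t$, the chord $\ell$ of $f$ lies above $L^-$. We show that $f\le\ell$ on $[s,s']$. If the parameter of $\ell$ is $0$ or $\infty$, then $f=\ell$ by admissibility. Otherwise, fix $\delta>0$ and condition on everything except the values of the lines $j_n,\dots,2k_n-1$ in the interior of $[ns,ns']$. With probability tending to one, the endpoints of these lines and the floor $g_{2k_n}$ lie below $n(\ell+\delta)$.

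Apply Lemma~\ref{lm:free} to $\ell+2\delta$, with the same number of lines. Condition this auxiliary family on staying above the floor and ending above $n(\ell(s')+\delta)$. The conditioning event has probability tending to one, uniformly in the floor. The conditioned family is a mixture of measures $\nu_{\phi,\psi}$ with the same floor as the original lines, higher endpoints, and no ceiling. By Lemma~\ref{lm:monotone}(a), it dominates the original lines. Hence $\bar g_{j_n}\le\ell+3\delta$ with probability tending to one. Letting $\delta\to0$ shows that $f$ is convex at $t$.

Concavity where $f<L^+$ follows in the same way, with $g_{-2k_n}$ as the ceiling. The last assertion is the case $j_n=\pm k_n$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Every point of the rectangle lies on a macroscopic cut. By Theorem~\ref{thm:hitting} and Proposition~\ref{prop:string} with $j_n=0$, the rescaled height under $\bbQ^{\alpha c,\beta c}$ converges in probability at each point to a deterministic limit $\fh^{\alpha\beta}(u)$. The convergence is uniform because the heights are Lipschitz. Along every cut,
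\begin{equation}\label{eq:identification}
 \fh^{\alpha\beta}\circ\gamma\text{ is the string from }\alpha\sfc\text{ to }\beta\sfc,\qquad \fh^{00}\circ\gamma=L^-,\qquad \fh^{11}\circ\gamma=L^+.
\end{equation}
Proposition~\ref{prop:clip} now gives the theorem, with $\cH^{\alpha\beta}$ as in \eqref{eq:clip}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:prop} and~\ref{thm:general}: Dependence on the boundary condition}\label{sec:properties}

\subsection{Comparison with a mixture}

The first weight in \eqref{eq:weight} equals
\[
 q^{N(G)}\max\bigl(q^{-m_1},q^{-G(1,b)}\bigr)\max\bigl(q^{-m_2},q^{-G(a,1)}\bigr).
\]
The maximum of two positive numbers lies between half of their sum and their sum. Replacing both maxima by sums, expanding, and normalizing proves the inequalities in Theorem~\ref{thm:general}(a). The statement about limit laws then follows from Theorem~\ref{thm:main}.

The ratio of any two of the four numbers $\pi^{\alpha\beta}_\bfm$, or its inverse, is a constant times $q^{m_1}$, $q^{m_2}$, $q^{m_1+m_2}$, or $q^{m_1-m_2}$. It lies in $[q^{\ell_n},q^{-\ell_n}]$ for only $O(n\ell_n)$ values of $\bfm$. This proves Theorem~\ref{thm:general}(b).

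\subsection{Extremality and slopes}

Apply Proposition~\ref{prop:obstacles}(a) to finitely many cuts passing through the points of a fine net. Together with \eqref{eq:identification}, Theorem~\ref{thm:hitting}(c), and Proposition~\ref{prop:clip}, this proves Theorem~\ref{thm:prop}(a) for each $\bbP^{\alpha\beta}$. Theorem~\ref{thm:general}(a) extends it to every $\bfm$.

We next prove Theorem~\ref{thm:prop}(c). Let $u\in\cN$ be an interior point at which $\fh:=\fh^{\alpha\beta}$ is differentiable, and write
\[
 \nabla\fh(u)=\Bigl(\frac{w_1}{1+w_1},\frac q{w_2+q}\Bigr),\qquad w_1,w_2\in[0,\infty].
\]
Since $\fh^{00}(u)<\fh^{11}(u)$, either $\fh(u)<\fh^{11}(u)$ or $\fh(u)>\fh^{00}(u)$. In the first case, $\fh$ is concave at $u$ along every cut. The cut that turns from right to down at $u$ gives $w_1\ge w_2$. The cut that turns from down to right gives $w_2\ge w_1$. In the second case both inequalities are reversed. So $w_1=w_2$, which is \eqref{eq:hyperbola}.

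Almost everywhere on $\{\cH^{\alpha\beta}=\fh\}$, the two gradients agree. Since $0\le\fh\le\sfc$, on the complement $\cH^{\alpha\beta}$ equals one of $I$, $J$, $I-\sa$, and $J-\sfb$. The slopes $(1,0)$ and $(0,1)$ also satisfy \eqref{eq:hyperbola}, and (c) follows.

\subsection{Nondegeneracy}

\begin{lm}\label{lm:corner}
There are $\varepsilon,\delta>0$ such that, with $k=\lfloor\varepsilon n\rfloor$ and with $\bbP^{00}$-probability tending to one,
\[
 G(a,k)\le\frac{ac}{a+b}-\delta n,\qquad G(k,b)\le\frac{bc}{a+b}-\delta n.
\]
\end{lm}

\begin{proof}
By symmetry, it is enough to prove the first bound. Apply the RSK correspondence to $\omega$. Under $\bbP^{00}$, the shape $\lambda$ has law proportional to $q^{|\lambda|}s_\lambda(1^a)s_\lambda(1^b)\one[\lambda_1\le c]$. Given $\lambda$, the tableau with entries at most $b$ is uniform, and $G(a,k)$ is the length of the first row of its subtableau with entries at most $k$. Let $X$ be the number of ones.

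We first bound $|\lambda|$. Let $\bbE_1$ denote the expectation at $q=1$, and set $W:=abc/(a+b)$. If $\mu$ is the complement of $\lambda$ in the rectangle $c^b$, then $s_\lambda(1^a)s_\lambda(1^b)=s_{c^b/\mu}(1^a)s_\mu(1^b)$. So at $q=1$, $\mu$ is the shape of the entries at most $b$ in a uniform tableau of shape $c^b$ with $a+b$ letters. This gives $\bbE_1|\lambda|=W$. It also identifies $\mu$ with an interior slice of a uniform lozenge tiling of a hexagon.

The limit shape of that tiling is smooth, with gradient in the open triangle, inside the inscribed ellipse \cite{CLP98}. Perturb it by $\eta$ times a smooth function that is supported in the ellipse and has nonzero integral along the slice. The entropy decreases by $O(\eta^2)$, whereas $|\lambda|/n^2$ changes linearly in $\eta$. For small $\eta$ of the appropriate sign, \eqref{eq:CKP} yields $\bbE_1q^{|\lambda|}\ge q^{W-2\delta_1n^2}$ for some $\delta_1>0$. Consequently,
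\begin{equation}\label{eq:size}
 \bbP^{00}\bigl(|\lambda|\ge W-\delta_1n^2\bigr)\le\frac{q^{W-\delta_1n^2}}{\bbE_1q^{|\lambda|}}\le q^{\delta_1n^2}.
\end{equation}

We next bound $X$ given $\lambda$. Set $l_i:=\lambda_i+b-i$. By the Weyl formula (see \cite{GP15}),
\[
 \bbE[e^{tX}\mid\lambda]=\frac{s_\lambda(e^t,1^{b-1})}{s_\lambda(1^b)}=\frac{(b-1)!}{(e^t-1)^{b-1}}\sum_{i=1}^b\frac{e^{tl_i}}{\prod_{j\ne i}(l_i-l_j)}.
\]
The sum is a divided difference. The Hermite--Genocchi formula therefore shows that
\[
 X+U_1+\dots+U_{b-1}\overset d=\frac{\sum_il_iE_i}{\sum_iE_i},
\]
where the $U_i$ are uniform on $[0,1]$, the $E_i$ are standard exponential, and all variables are independent. The $l_i$ lie in $[0,b+c]$, and their average is $|\lambda|/b+(b-1)/2$. Also, $\sum_iU_i\ge(b-1)/2$ with probability $1/2$. Hence Bernstein's inequality shows that, for each $\delta>0$, the conditional probability of $X\ge|\lambda|/b+\delta n$ is exponentially small in $n$, uniformly in $\lambda$.

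Combining this with \eqref{eq:size}, we find $\delta,\delta_2>0$ such that $\bbP^{00}(X\ge W/b-\delta n)\le e^{-\delta_2n}$. Lemma~\ref{lm:tableau}, applied to the subtableau with entries at most $k$, gives
\[
 \bbP^{00}\bigl(G(a,k)\ge W/b-\delta n\bigr)\le\binom{c+k}{k}e^{-\delta_2n}.
\]
The right side tends to zero if $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}(b)]
Set $x_0:=ac/(a+b)$. If $G$ has law $\bbP^{00}$, then $c-G(a+1-i,b+1-j)$ has law $\bbP^{11}$. Consider the box $a-k<i\le a$, $1\le j\le k$. By Lemma~\ref{lm:corner}, with probability tending to one, $G\le x_0-\delta n$ on this box under $\bbP^{00}$, and $G\ge x_0+\delta n$ on it under $\bbP^{11}$. Let $\mathsf x_0:=\lim x_0/n$ and $u:=(\sa-\varepsilon/2+\mathsf x_0,\ \varepsilon/2+\mathsf x_0)$. Then \eqref{eq:GH} gives $\cH^-(u)\le\mathsf x_0-\eta$ and $\cH^+(u)\ge\mathsf x_0+\eta$ for all small $\eta>0$.
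\end{proof}

\subsection{Critical directions}

\begin{proof}[Proof of Theorem~\ref{thm:general}(c)]
Choose $\eta>0$ smaller than half the distance from $\cH^-$ to every $\cH^{\alpha\beta}$ that differs from it. Let $o(\bfm)$ be the odds, under $\bbP_\bfm$, of the event $\|H_n-\cH^-\|_\infty<\eta$. By Theorems~\ref{thm:main} and~\ref{thm:prop}(b), $o(c,c)\to\infty$ and $o(0,0)\to0$.

Move from $(c,c)$ to $(0,0)$ by decreasing one coordinate at a time. Each move multiplies the weight of every configuration in \eqref{eq:weight} by $1$ or $q$, so it changes the odds by a factor in $[r^2,r^{-2}]$. Hence, for large $n$, some $\bfm(n)$ has odds in $[r,r^{-1}]$. Together with Theorem~\ref{thm:general}(a), this proves the claim.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sub} and~\ref{thm:super}: Explicit limit shapes}\label{sec:explicit}

\subsection{Small $r$}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
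For the process \eqref{eq:matching}, $h(nu)/n$ converges to $\min_w\Pi_w(u)$ \cite{Sep97}. This minimum equals $(2r\sqrt{IJ}-q(I+J))/(1-q)$ if $q\le I/J\le1/q$, and $\min(I,J)$ otherwise. Under the assumption of the theorem, the event $h(A,B)\le c$ has probability tending to one. This gives $\fh^{00}$, and rotation gives $\fh^{11}$.

Let $f$ be the claimed expression for $\fh^{01}$. Since $\Pi_{w_*}(\mathsf z)=\sfc$, we have $\fh^{00}\le\Pi_{w_*}\le\fh^{11}$, so $f$ lies between the obstacles. For $u$ in the quadrant, $\Pi_w(u)$ is a convex function of $w/(1+w)$. It follows that $\Lambda(\mathsf z)>0$ and that
\[
 f(u)=\min_{w\ge w_*}\Pi_w(u)\quad\text{if }\Lambda(u)\le\Lambda(\mathsf z),\qquad
 f(u)=\sfc-\min_{w\ge w_*}\Pi_w(\mathsf z-u)\quad\text{if }\Lambda(u)\ge0.
\]
A minimum of free lines is concave at every point, and a maximum is convex. Thus, along any cut, $f$ is concave where $f<\fh^{11}$ and convex where $f>\fh^{00}$. It is therefore the string from $0$ to $\sfc$, and \eqref{eq:identification} completes the proof.
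\end{proof}

\subsection{A line with a free endpoint}

For the rest of the section, assume the hypotheses of Theorem~\ref{thm:super}, and fix a macroscopic cut. Let $Z_x$ be the total weight $\sum\prod\varpi$ in the definition of $\bbQ^{0,x}$, and set
\[
 p_n(v):=\sum_{x=0}^c(rv)^x\,\frac{Z_x}{Z_0},\qquad \mathsf x(v):=P_v(\sA,0).
\]

\begin{lm}\label{lm:toeplitz}
For $v>0$, $n^{-1}\log p_n(v)$ converges to an analytic function $U(v)$ satisfying $vU'(v)=\mathsf x(v)$. The function $\mathsf x$ is an increasing bijection from $(0,\infty)$ onto $(0,\sfc)$.
\end{lm}

\begin{proof}
Let $Z_x^{(M)}$ be the total weight of the ensemble \eqref{eq:ensemble} in which $g_0$ goes from $0$ to $x$. By Theorem~\ref{thm:hitting}, $Z_x^{(M)}/Z_0^{(M)}\to Z_x/Z_0$ as $M\to\infty$ with $n$ fixed. Let $\Gamma$ be the Toeplitz matrix with symbol $|1+rz|^{2A}$, indexed by $\{-M,\dots,c+M\}$. By the Lindstr\"om--Gessel--Viennot lemma, $r^xZ_x^{(M)}$ is the minor of $\Gamma$ with the rows $\{1,\dots,c\}$ and the columns $\{0,\dots,c\}\setminus\{x\}$ deleted.

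Jacobi's identity expresses this minor as $\det\Gamma$ times the complementary $c\times c$ minor of $(-1)^{i+j}\Gamma^{-1}(i,j)$. The symbol is positive and continuous. Hence, as $M\to\infty$, these entries converge to the Fourier coefficients of $|1-rz|^{-2A}$. The Andr\'eief and Heine formulas now give
\[
 p_n(v)=\bbE\prod_{j=1}^c(1+vz_j)=\prod_{j=1}^c(1+v\zeta_j).
\]
Here the points $z_j$ on the unit circle have density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_j|1-rz_j|^{-2A}$. The $\zeta_j$ are the zeros of the orthogonal polynomial of degree $c$ for this weight, and they lie in the unit disc.

Set $\rho:=\sA/\sfc$. The empirical measure of the $z_j$ converges to the unique minimizer of
\[
 -\iint\log|z-z'|\,d\mu\,d\mu+2\rho\int\log|1-rz|\,d\mu;
\]
see \cite{HP00}. We find the minimizer as in the Gross--Witten model \cite{GW80}. Let $R(z):=\sqrt{z^2-2z\cos\theta+1}$, with $R(0)=1$ and the cut along the arc $|\arg z|\le\theta$ of the unit circle. Define
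\[
 F(z):=\rho\Bigl(\frac{rz}{1-rz}-\frac r{z-r}\Bigr)+F_1(z),\qquad F_1(z):=\frac{r(\rho-1)(1+z)R(z)}{(1-rz)(z-r)}.
\]
By \eqref{eq:theta}, $R(r)=\rho(1-r)/(\rho-1)$, so the pole at $z=r$ cancels. Also $F(0)=1$ and $F(1/z)=-F(z)$. At $z=e^{i\varphi}$, approached from inside, the real part of $F$ is
\[
 \frac{2r(\rho-1)\cos(\varphi/2)\sqrt{2\cos\varphi-2\cos\theta}}{|1-rz|^2}
\]
on the arc, and zero off it. Thus $F(z)=\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)$ for a probability measure $\mu$ on the arc. The $\varphi$-derivative of the effective potential $-2\int\log|z-\zeta|\,d\mu(\zeta)+2\rho\log|1-rz|$ is $-\operatorname{Im}F_1$. It vanishes on the arc and is positive for $\theta<\varphi<\pi$. Since the potential is even in $\varphi$, the Euler--Lagrange conditions hold, and $\mu$ is the minimizer.

The zeros have the same limit, by the following argument from \cite{Sim09}. Let $\Theta$ be multiplication by $z$, and let $P$ be the orthogonal projection onto the polynomials of degree less than $c$. The contractions $(P\Theta P)^k$ and $P\Theta^kP$ agree on a subspace of codimension $k$, so $|\sum_j\zeta_j^k-\bbE\sum_jz_j^k|\le2k$. Hence the balayage onto the circle of any limit of the zero distributions is $\mu$. The Poisson kernel is positive and $\mu$ vanishes on an arc. So such a limit has no mass in the open disc, and it equals $\mu$.

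It follows that $n^{-1}\log|p_n|$ converges in $L^1_{\rm loc}(\mathbb C)$ to $U(v):=\sfc\int\log|1+v\zeta|\,d\mu(\zeta)$, and that its upper limit is at most $U$ at every point. Since $-1$ is not in the support of $\mu$, $U$ is harmonic near $(0,\infty)$. The coefficients of $p_n$ are positive, so $p_n(v)\ge|p_n(v')|$ whenever $|v'|\le v$. Averaging over such $v'$ near $v$ gives the matching lower limit at each $v>0$. Finally,
\[
 vU'(v)=\frac\sfc2\bigl(1-F(-v)\bigr)=P_v(\sA,0).
\]
This function is nondecreasing, because $\log p_n$ is convex in $\log v$. It is analytic, with limits $0$ and $\sfc$, so it is strictly increasing.
\end{proof}

Let $f_v$ be the string from $0$ to $\mathsf x(v)$, which exists by Proposition~\ref{prop:string}. We abbreviate $P_v(\gamma(t))$ to $P_v(t)$. This is the free line with parameter $rv$ that ends at $\mathsf x(v)$.

\begin{lm}\label{lm:tangent}
For every $v>0$, $f_v=P_v$ near $t=\sT$.
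\end{lm}

\begin{proof}
Take $M=\lceil Kn\rceil$. In the ensemble \eqref{eq:ensemble}, let $g_0$ start at $0$, and let its endpoint $x\in\{0,\dots,c\}$ be free, with an extra weight $(rv)^x$. By Theorem~\ref{thm:hitting}, the law of $x$ is proportional to $(rv)^xZ_x$ up to a factor tending to one uniformly. Lemma~\ref{lm:toeplitz} and Chernoff's bound give $x/n\to\mathsf x(v)$ in probability. By Proposition~\ref{prop:string}, the lines $\bar g_1,\bar g_0,\bar g_{-1}$ converge to $L^-,f_v,L^+$.

These three limits are distinct at $\sT$. Hence, for small $\varepsilon$ and with probability tending to one, no trajectory started from $g_0(T-\lfloor\varepsilon n\rfloor)$ can reach $g_1$ or $g_{-1}$. Given everything else, the last $\lfloor\varepsilon n\rfloor$ increments of $g_0$ are then independent. Their means are the slopes of a free line with parameter $rv$. The law of large numbers completes the proof.
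\end{proof}

\subsection{The envelope}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $t(v)<\sT$ be the last time at which $f_v$ touches $L^-$ or $L^+$. By Lemmas~\ref{lm:comparison}(b) and~\ref{lm:tangent}, $f_v=P_v$ on $[t(v),\sT]$. By Lemma~\ref{lm:comparison}(a),
\begin{equation}\label{eq:order}
 0\le f_{v'}-f_v\le\mathsf x(v')-\mathsf x(v)\qquad\text{for }v<v'.
\end{equation}
The function $\Psi(v,t):=\partial_vP_v(t)$ is continuous, and it is strictly increasing in $t$.

\emph{Step 1: $\Psi(v,t(v))=0$.} Let $t>t(v)$. By \eqref{eq:order}, $t>t(v')$ for all $v'$ near $v$. So $P_{v'}(t)=f_{v'}(t)$ is nondecreasing in $v'$ near $v$. Letting $t\downarrow t(v)$ gives $\Psi(v,t(v))\ge0$.

Suppose that $f_v$ touches $L^-$ at $t(v)$. For $v'<v$ we have $f_{v'}\le f_v<L^+$ on $(t(v),\sT]$, so $f_{v'}$ is concave there. By Lemma~\ref{lm:comparison}(c),
\[
 P_{v'}(t(v))\ge f_{v'}(t(v))\ge L^-(t(v))=P_v(t(v)).
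\]
Hence $\Psi(v,t(v))\le0$. If $f_v$ touches $L^+$ instead, use $v'>v$ and convexity. We conclude that $t(v)$ is continuous in $v$, and that $\Psi(v,t)>0$ exactly when $t>t(v)$.

\emph{Step 2: the obstacles touch.} Suppose that $L^-<L^+$ everywhere. Then the two sets $\{v:P_v(t(v))=L^\pm(t(v))\}$ are closed and disjoint, and they cover $(0,\infty)$. For small $v$ we have $f_v\le L^-+\mathsf x(v)<L^+$. By connectedness, the last contact is with $L^-$ for every $v$. Then $f_v=L^-$ on $[0,t(v)]$, so $f_v<L^+$ everywhere. Lemma~\ref{lm:comparison}(c) gives $P_v(0,\sA)\ge f_v(0)=0$. But $P_v(0,\sA)\to-\sa$ as $v\to\infty$, a contradiction.

\emph{Step 3: conclusion.} Let $t_1\le t_2$ be the first and last times at which $L^-=L^+$. By Lemma~\ref{lm:comparison}(a), the obstacles agree on $[t_1,t_2]$. Clearly $t(v)\ge t_2$. So, by Step~1, $\cS(\gamma(t))=\{f_v(t):t>t(v)\}$ is empty for $t\le t_2$.

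Let $t>t_2$. Then $\cS(\gamma(t))\subset(L^-(t),L^+(t))$. By Lemma~\ref{lm:comparison}(a) on $[t_2,\sT]$, $f_v(t)$ moves continuously from $L^-(t)$ to $L^+(t)$ as $v$ goes from $0$ to $\infty$. If $t\le t(v)$, then $f_v$ agrees with one obstacle at both $t_2$ and $t(v)$, and hence at $t$. Therefore $\cS(\gamma(t))=(L^-(t),L^+(t))$.

By reflection, $\cS(\gamma(t)^*)$ equals $(L^-(t),L^+(t))$ for $t<t_1$ and is empty otherwise. On $[t_2,\sT]$, a string equals $L^-$ if it ends at $0$, and $L^+$ if it ends at $\sfc$. The same holds on $[0,t_1]$ for its starting point. The theorem now follows from \eqref{eq:identification}.
\end{proof}

\end{document}
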